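\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathbb E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Rigidity for non-variational Lane--Emden equations]{Optimal Rigidity
Results for Hessian Quotient and Other Non-Variational Equations of
Lane--Emden Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study nonnegative entire admissible solutions of
$f(\lambda(-D^2u))=u^p$ for concave operators $f$, without using
variational or conformal structure. For every Hessian quotient
$f=(\sigma_k/\sigma_l)^{1/(k-l)}$ with $0\le l<k<\frac n2$ we prove that
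there is a critical exponent $p_*$ with three properties. Below $p_*$ the
only solution is zero. At $p_*$ all nonzero solutions are translations and
dilations of one radial bubble. Above $p_*$ positive solutions exist.
Nothing is assumed at infinity. The case $l=0$ is a recent theorem of Dai,
Fu, Gui and Qin, of which we obtain a short proof. We prove the same result,
with an explicit exponent and explicit bubbles, for the
$m$-Monge--Amp\`ere operators of Harvey and Lawson. Both results come from a
general theorem, which reduces the Gidas--Spruck and
Caffarelli--Gidas--Spruck theorems for a concave operator to a planar
ordinary differential equation and one pointwise inequality for eigenvalues.
\end{abstract}

\maketitle

\noindent\textit{2020 Mathematics Subject Classification.} 35J60, 35B53, 35B33.

\smallskip
\noindent\textit{Keywords.} Hessian quotient equations, Liouville theorems,
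Classification results, Critical exponent, Two-point maximum principle.

\section{Introduction}

\subsection{Background and setting of the problem}

This paper classifies the $C^2$ solutions of
\begin{equation}\label{eq:main}
 u\ge0,\qquad \lambda(-D^2u)\in\overline\Gamma,\qquad
 f\bigl(\lambda(-D^2u)\bigr)=u^p\quad\text{in }\R^n,
\end{equation}
where $n\ge3$, $p>0$, and $\lambda(\cdot)$ is the vector of eigenvalues. The
pair $(f,\Gamma)$ is always of Caffarelli--Nirenberg--Spruck type \cite{CNS}.
This means that $\Gamma$ is an open convex symmetric cone with
$\Gamma_n\subset\Gamma\subset\Gamma_1$, where
$\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$, and that
$f\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ is symmetric, concave and
homogeneous of degree one, with
\[
 f_i:=\partial f/\partial\lambda_i>0\ \text{ in }\Gamma,\qquad
 f=0\ \text{ on }\partial\Gamma,\qquad f(1,\dots,1)=1 .
\]
The main examples are the Hessian quotients \cite{CNS,Tr}
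\[
 f_{k,l}=\Bigl(\frac{\sigma_k/\binom nk}{\sigma_l/\binom nl}\Bigr)^{\frac1{k-l}}
 \quad\text{on }\Gamma_k,\qquad 0\le l<k\le n,
\]
and the $m$-Monge--Amp\`ere operators of Harvey and Lawson \cite{HL},
\[
 \mathcal M_m=\prod_{|I|=m}\Bigl(\frac1m\sum_{i\in I}\lambda_i\Bigr)^{1/\binom nm},
\]
defined on the cone where all the factors are positive.

For the Laplacian, Gidas and Spruck \cite{GS} excluded positive solutions
when $p<\frac{n+2}{n-2}$, and Caffarelli, Gidas and Spruck \cite{CGS} found
all solutions when $p=\frac{n+2}{n-2}$. Li and Li \cite{LL} extended both
theorems to general conformally invariant operators. Their method of moving
spheres does not apply to functions of the Hessian.

For such operators, arguments that use only one side of the equation stop at
a Serrin-type exponent \cite{CL,AS}. For the $k$-Hessian $f_{k,0}$ this
exponent is $\frac n{n-2k}$, by Phuc and Verbitsky \cite{PV} and Ou
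\cite{Ou}. Radial solutions were studied by Wang and Lei \cite{WL}. Dai, Fu,
Gui and Qin \cite{DFGQ} recently reached the sharp exponent
$\frac{n+2}{n-2k}$ and classified the critical solutions. (Their operator
has degree $k$, so their exponents are $k$ times ours.) See \cite{MZ} for
isolated singularities. The proof in \cite{DFGQ} relies on divergence-free
Newton tensors, a Pohozaev identity, explicit bubbles and a Pogorelov
estimate.

None of these tools is available for a general quotient. Since
$f_{k,l}\le f_{k,0}$, the results of \cite{PV,Ou} exclude solutions for
$p\le\frac n{n-2k}$. As far as we know, nothing beyond this range has been
proved when $l\ge1$. The recent rigidity theorems for quotients, such as
\cite{QYZZ}, concern constant right-hand sides. Even the critical exponent
has to be identified, since it is not given by a Sobolev inequality. Felmer
and Quaas \cite{FQ} met the same phenomenon for radial solutions of Pucci's
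equations.

\subsection{Main results}

Equation \eqref{eq:main} is invariant under translations and dilations. For
a radial solution $U$ with $U(0)=1$ we therefore consider the family
\begin{equation}\label{eq:bubble}
 u(x)=\theta\,U\bigl(\theta^{\frac{p-1}2}|x-x_0|\bigr),\qquad
 \theta>0,\quad x_0\in\R^n .
\end{equation}

\begin{theorem}\label{thm:quot}
Let $0\le l<k<\frac n2$ and $f=f_{k,l}$. There is an exponent
$p_*=p_*(n,k,l)$ with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item If $0<p<p_*$, every $C^2$ solution of \eqref{eq:main} is zero.
\item If $p=p_*$, there is a positive radial solution $U$ with $U(0)=1$, and
every nonzero $C^2$ solution has the form \eqref{eq:bubble}.
\item If $p>p_*$, there is a positive radial solution.
\end{enumerate}
In {\rm(ii)}, $r^{(n-2k)/k}U(r)$ has a positive limit as $r\to\infty$.
Moreover, $p_*=\frac{n+2}{n-2k}$ if $l=0$, and
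\begin{equation}\label{eq:bounds}
 \frac{n+2}{n-2k}<p_*\le\frac{n+\frac{2k}{k-l}}{n-2k}\qquad\text{if }l\ge1 .
\end{equation}
\end{theorem}

The case $l=0$ is the result of \cite{DFGQ} for classical solutions. For
$l\ge1$ the exponent is determined by a shooting problem in the plane, and we
claim no closed formula for it. For the second family everything is explicit.

\begin{theorem}\label{thm:MA}
Let $3\le m\le n$ and $f=\mathcal M_m$. Then {\rm(i)--(iii)} hold with
\[
 p_*=\frac{m(n+2)}{n(m-2)},\qquad
 U(r)=\Bigl(1+\frac{r^2}{m-2}\Bigr)^{-\frac{m-2}2}.
\]
\end{theorem}

To state the general result, define $\mu$ by
$(-\mu,1,\dots,1)\in\partial\Gamma$, and put
\[
 \phi(t)=f(t,1,\dots,1),\qquad \psi=\phi/\phi'\qquad(t>-\mu).
\]
For a decreasing radial solution $U$, the quantities $t=rU''/U'$ and
$Y=-prU'/U$ satisfy, in the variable $s=\log r$,
\begin{equation}\label{eq:ode}
 \dot t=-\psi(t)(t+Y-1),\qquad \dot Y=Y(1+t+Y/p).
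\end{equation}
The point $(t,Y)=(1,0)$ is a saddle with eigenvalues $2$ and $-n$. The branch
of its unstable manifold in $\{Y>0\}$ is called the \emph{regular orbit}. Our
first condition asks for a fast-decaying radial solution.

\smallskip
\begin{itemize}
\item[(R)] For some $p_*>1$ the regular orbit with $p=p_*$ is a graph
$Y=Y_*(t)$ over $(-\mu,1)$, on which
$\omega_*(t):=\psi(t)(t+Y_*(t)-1)>0$, and
$Y_*(t)\to p_*(\mu-1)>\mu+1$ as $t\downarrow-\mu$.
\end{itemize}
\smallskip

The corresponding radial solution with $U(0)=1$ is the \emph{bubble}. Next
let
\[
 \Sigma(t)=\{\lambda\in\Gamma:\ \lambda_1=t,\ f(\lambda)=\phi(t)\},
 \qquad \Phi_i=f_i/f,
\]
and define the \emph{deficit} of $\lambda\in\Sigma(t)$ by
\begin{equation}\label{eq:deficit}
 \D(\lambda,\omega)=\sum_{\alpha=2}^n\Phi_\alpha\lambda_\alpha(\lambda_\alpha-1)
 +\omega\Bigl(\Phi_1-\frac1{\psi(t)}\Bigr).
\end{equation}
It vanishes at the radial point $(t,1,\dots,1)$. The second condition asks
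that this be a minimum.

\smallskip
\begin{itemize}
\item[(D)] For every $t_1<1$ there is $\delta>0$ such that
$\D(\lambda,\omega)\ge0$ whenever $-\mu<t\le t_1$, $\lambda\in\Sigma(t)$ and
$\omega_*(t)\le\omega\le\omega_*(t)+\delta$.
\end{itemize}

\begin{theorem}\label{thm:gen}
If $(f,\Gamma)$ satisfies {\rm(R)} and {\rm(D)}, then {\rm(i)--(iii)} hold.
\end{theorem}

The classification rests on a rigidity property that does not need (D).

\begin{theorem}\label{thm:gap}
Assume {\rm(R)} and let $p=p_*$. If $C^2$ solutions $u_i$ of \eqref{eq:main}
converge locally uniformly to the bubble, then $u_i$ has the form
\eqref{eq:bubble} for all large $i$.
\end{theorem}

The proof of (i) also gives a universal bound in arbitrary domains.

\begin{corollary}\label{cor:univ}
Assume {\rm(R)}, {\rm(D)} and $1<p<p_*$. Every $C^2$ solution of the equation
\eqref{eq:main} in a domain $\Omega\ne\R^n$ satisfies
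\[
 u(x)\le C(f,p)\operatorname{dist}(x,\partial\Omega)^{-\frac2{p-1}} .
\]
\end{corollary}

\begin{remark}
The restrictions $k<\frac n2$ and $m\ge3$ lose nothing. In the other cases
$\mu\le1$, so $\lambda(D^2\log|x|)\notin\Gamma$. Comparison with
$\min_{\partial B_1}u-\varepsilon\log|x|$ then shows that a positive solution
attains its infimum. This is impossible for a strictly superharmonic function.
\end{remark}

\subsection{The main difficulties and the key ingredients of the proof}

There are three difficulties. We have no integral identity. The bubble is not
explicit. Finally, interior $C^2$ estimates fail for Hessian quotients in
general (see the discussion in \cite{LW}), so blow-up limits are only
viscosity solutions. We deal with these as follows.

\smallskip
\noindent\textbf{Two-point comparison.} For a decreasing profile $V$ we show
that $V^{-1}\circ u$ is $1$-Lipschitz. At an extremal pair of points, the
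curvatures of the two level sets are linked by a Riccati equation, and the
deficit \eqref{eq:deficit} measures how $f$ changes along it. Gradient
comparisons with model solutions go back to Modica \cite{Mo} and Kr\"oger
\cite{Kr}, and the use of translated limits to \cite{CGSe}. A two-point form
appears in Andrews and Xiong \cite{AX}. For $\sigma_k$, a one-point
$P$-function built from the explicit bubbles is used in \cite[\S6]{DFGQ}.

\smallskip
\noindent\textbf{The deficit inequality.} For $f_{k,0}$, condition (D) is
closely related to the quantitative Newton--Maclaurin inequality of
\cite{DFGQ}. For quotients the last term in \eqref{eq:deficit} can have
either sign, so we need two-sided bounds on $\omega_*$. We then use the
multi-affine structure to reduce (D) to finitely many configurations.
Reductions of this kind are classical; compare \cite{Lin}.

\smallskip
\noindent\textbf{Isolation of the bubble.} By concavity of $f$ and convexity
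of $u^p$, the difference $u-U$ is a supersolution of the linearized equation
in all of $\R^n$. Together with $u>0$, this replaces every estimate at
infinity. A linearization with a signed remainder is used for the Yamabe
equation in \cite{HJ}.

\subsection{Notation}

We write $F(A)=f(\lambda(A))$ and $F^{ij}=\partial F/\partial A_{ij}$, and we
extend $f$ by zero outside $\Gamma$. Then $F$ is continuous and nondecreasing
on all symmetric matrices. A dot denotes $d/ds$. Concavity and homogeneity give
\begin{equation}\label{eq:basic}
 f\le\frac{\sigma_1}n\ \text{ on }\overline\Gamma,\qquad \sum_if_i\ge1,\qquad
 t<\psi(t)\le n\phi(t)\quad(-\mu<t\le1),
\end{equation}
and $\psi(1)=n$. A nonzero solution of \eqref{eq:main} is superharmonic, and
therefore positive. Its eigenvalues then lie in $\Gamma$, and it is smooth by
the Evans--Krylov and Schauder theorems \cite{CC}.

Section \ref{sec:alg} verifies (R) and (D) for the two families, which reduces
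Theorems \ref{thm:quot} and \ref{thm:MA} to Theorem \ref{thm:gen}. Section
\ref{sec:two} contains the two-point comparison. Section \ref{sec:liou} proves
(i), (iii) and Corollary \ref{cor:univ}. Section \ref{sec:class} proves
Theorem \ref{thm:gap} and (ii).

\section{Radial solutions and the deficit inequality}\label{sec:alg}

\subsection{Profiles}\label{ss:prof}

We need a perturbation of \eqref{eq:ode}. Let $p>1$, let $\kappa(s)\ge1$ be
continuous, and let $(t,Y)\in(-\mu,1)\times(0,\infty)$ solve
\begin{equation}\label{eq:kode}
 \dot t=-\omega,\qquad \omega=\psi(t)\bigl(\kappa(t+Y)-1\bigr),\qquad
 \dot Y=Y\bigl(1+\kappa(t+Y/p)\bigr).
\end{equation}
Then
\begin{equation}\label{eq:Yphi}
 \frac d{ds}\log\bigl(Y\phi(t)\bigr)=2-\frac{p-1}p\,\kappa Y .
\end{equation}
Define $V>0$, $\rho>0$ and $r$ by
\[
 \dot V=-\kappa YV/p,\qquad \rho^2V^{p-1}=Y\phi(t)/p,\qquad \dot r=\kappa\rho .
\]
By \eqref{eq:Yphi} we have $\dot\rho=\rho$. Regard $V$ as a function of $r$.
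Then $|V'|=YV/(p\rho)$ and $\frac d{ds}\log|V'|=\kappa t$. Hence
\begin{equation}\label{eq:prof}
 -V''=bt,\qquad -V'=b\rho,\qquad\text{where }b=V^p/\phi(t).
\end{equation}
We call $V$ a \emph{profile} of the orbit. It is unique up to translation in
$r$ and the dilations $V_\theta(r)=\theta V(\theta^{(p-1)/2}r)$.

Suppose that, as $s\to-\infty$, we have $t\to1$, $\kappa\to1$ and
$Y=O(e^{2s})$. Take $r=\int_{-\infty}^s\kappa\rho$. Then $r/\rho\to1$ and $V$
has a positive limit, so $V(|x|)$ is $C^2$ near the origin, with
$-D^2V(0)=V(0)^p\,\mathrm{Id}$. If $\kappa\equiv1$, then $r=\rho$, and
$V(|x|)$ solves the equation by \eqref{eq:prof}. In particular (R) yields an
entire radial solution $U$, and
\begin{equation}\label{eq:decay}
 U=r^{1-\mu+o(1)},\qquad |U'|=r^{-\mu+o(1)}\qquad(r\to\infty).
\end{equation}

\subsection{The critical orbit of a Hessian quotient}

Let $f=f_{k,l}$ with $k<\frac n2$, so that $\mu=\frac{n-k}k$. Put
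\[
 d=k-l,\qquad z=\frac{1-t}n\in\Bigl(0,\frac1k\Bigr),\qquad
 A_0=1-kz,\qquad B_0=1-lz .
\]
Then $\phi^d=A_0/B_0$ and $\psi=nA_0B_0$.

\begin{lemma}\label{lem:orbit}
Condition {\rm(R)} holds, $p_*$ is as stated in Theorem \ref{thm:quot}, and
\begin{equation}\label{eq:Ebounds}
 2z\le\omega_*/\psi\le2z/B_0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $t+Y-1=2z\zeta$ and $\zeta_p=\frac12(p(n-2k)-n)$. Then \eqref{eq:ode}
becomes
\[
 \dot z=2z\zeta A_0B_0,\qquad
 \dot\zeta=(n+2\zeta)\Bigl[A_0(1-B_0\zeta)+\frac zp(\zeta-\zeta_p)\Bigr],
\]
and the regular orbit is the unstable manifold of $(z,\zeta)=(0,1)$. We need
an orbit with $1\le\zeta\le1/B_0$ that tends to $(1/k,\zeta_p)$. If $l=0$,
take $\zeta_p=1$ and $\zeta\equiv1$.

Let $l\ge1$ and $1<\zeta_p\le k/d$. The initial slope of the orbit is
\[
 \frac{d\zeta}{dz}=\frac{n+2}{n+4}\Bigl(l-\frac{\zeta_p-1}p\Bigr)\in(0,l).
\]
So the orbit starts in the region $1<\zeta<\min\{\zeta_p,1/B_0\}$. It cannot
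leave through $\zeta=1/B_0$, because there $\dot\zeta\le0$ while $1/B_0$
increases. An exit through $\zeta=\zeta_p$ is therefore transversal. On
$\zeta=1$ the bracket equals $z(lA_0-(\zeta_p-1)/p)$, and the second factor
is strictly decreasing in $z$. A tangential first contact would thus have
$\ddot\zeta<0$, which is impossible. So this exit is transversal too.

The two kinds of exit define disjoint open sets of parameters. The first kind
occurs for $\zeta_p$ near $1$, and it does not occur for $\zeta_p=k/d$. By
connectedness, for some $\zeta_p\in(1,k/d]$ the orbit stays in the region.
Along it $z\to1/k$. If $\zeta\le\zeta_p-\varepsilon$ at a sufficiently late
time, then $\zeta$ decreases at a definite rate and reaches $1$. Hence
$\zeta\to\zeta_p$.
\end{proof}

The limit point is a hyperbolic saddle, so $Y_*/p_*\to\mu-1$ exponentially in
$s$. This gives the asymptotics of $U$ stated in Theorem \ref{thm:quot}.

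\subsection{The deficit inequality for Hessian quotients}

\begin{proposition}\label{prop:quot}
For $0\le l<k<\frac n2$, the operator $f_{k,l}$ satisfies {\rm(D)}.
\end{proposition}

\begin{proof}
We write $\lambda=(t,\nu)$, $\sigma_i=\sigma_i(t,\nu)$ and
$\sigma_i'=\sigma_i(\nu)$, with $\sigma_i=\sigma_i'=0$ for $i<0$. Put
$E=\omega/\psi$.

\medskip
\noindent\emph{Step 1: $\D\ge0$ for $t\ge0$ and every $\omega\ge0$.}
For $1\le i\le k$ let $\mu_i=\frac{n-i}i$, and define $r_i$ and $\pi_i$ by
\[
 \sigma_i'=\mu_ir_i\sigma_{i-1}',\qquad
 \pi_i=\frac{\sigma_{i-1}'}{\sigma_i}=\frac1{\mu_ir_i+t}>0,\qquad \pi_0=0 .
\]
Since $\nu\in\Gamma_{k-1}$, Newton's inequalities give $r_1\ge\dots\ge r_k$,
and $r_i>0$ for $i<k$. The condition $f(\lambda)=\phi(t)$ reads
\[
 r_{l+1}\cdots r_{k-1}\,\gamma=\gamma',\qquad
 \gamma=\frac{\mu_kr_k+t}{\mu_k+t},\qquad
 \gamma'=\frac{\mu_l+t/r_l}{\mu_l+t},
\]
with $\gamma'=1$ if $l=0$. It forces $r_k\le1$, and $r_l\ge1$ if $l\ge1$.
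Since $d\,\Phi_1=\pi_k-\pi_l$, we get $\Phi_1\ge1/\psi$. It remains to treat
the sum in \eqref{eq:deficit}. We have
\[
 d\sum_{\alpha\ge2}\Phi_\alpha\lambda_\alpha(\lambda_\alpha-1)
 =G_l-G_k-d+t\pi_k-t\pi_l,\qquad
 G_i=\frac{(i+1)\sigma_{i+1}'+it\sigma_i'}{\sigma_i}.
\]
Newton's inequalities give
\[
 G_k\le(n-1-k)r_k+t\pi_kr_k,\qquad G_l\ge(n-1-l)r_{l+1}+t\pi_lr_l,
\]
where terms containing $\pi_0$ are absent. With $r=r_{l+1}\ge r_k$, the sum is
thus at least
\[
 d(r-1)+t\pi_l(r_l-1)+t\pi_k(1-r_k)=d(r-1)+\frac1{\gamma'}-\frac{r_k}\gamma .
\]
This is nonnegative if $r\ge1$. If $r<1$, use $\gamma'\le r^{d-1}\gamma$ and
$\gamma\le1$. The expression is then at least $(d-1)r+r^{1-d}-d$, which is
nonnegative by the arithmetic--geometric mean inequality.

\medskip
\noindent\emph{Step 2: reduction for $t<0$.}
Let $C>0$ be the value of $\sigma_k/\sigma_l$ on $\Sigma(t)$. For $j\ge0$ put
$K=k-j$ and $L=l-j$. For $\nu\in\R^{n-1-j}$ define
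\begin{align*}
 R_j&=\sigma_K-C\sigma_L,\\
 P_j&=(l+1)C\sigma_{L+1}-(k+1)\sigma_{K+1}-d(1+E)C\sigma_L\\
 &\qquad+(\omega+t-t^2)(\sigma_{K-1}'-C\sigma_{L-1}').
\end{align*}
These polynomials are symmetric and affine in each entry of $\nu$. Their
derivatives in one entry are $R_{j+1}$ and $P_{j+1}$, evaluated at the
remaining entries. The identity
$\sum_i\lambda_i^2\partial_i\sigma_k=\sigma_1\sigma_k-(k+1)\sigma_{k+1}$ shows
that $P_0=d\sigma_k\D$ on $\Sigma(t)$. Let
\[
 S_j=\{\nu:(t,\nu)\in\Gamma_K,\ R_j=0\}\qquad(0\le j\le l),
\]
and, if $d\ge2$, let $S_{l+1}=\{\nu:(t,\nu)\in\partial\Gamma_{d-1}\}$. We prove
$P_j\ge0$ on $S_j$ by downward induction on $j$. In this step we show that,
for $j\le l$, it suffices to check points whose entries are all equal.

If $K=1$, then $S_j$ is a hyperplane on which $P_j$ equals a constant minus
$(k+1)\sigma_2$, and the assertion is clear. Let $K\ge2$. We use two standard
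facts. First, for $L\ge0$ the set $\{(t,\nu)\in\Gamma_K:R_j\ge0\}$ is closed.
Second, by ellipticity, deleting an entry of $\nu$ from a point of
$\Gamma_K\cap\{R_j\ge0\}$ gives a point of $\Gamma_{K-1}\cap\{R_{j+1}>0\}$.

Take $\nu\in S_j$ and fix all entries except $\nu_1,\nu_2$. The second fact,
applied twice, shows that the equation $R_j=0$ has the form
$(\nu_1-c_1)(\nu_2-c_1)=c_2$ with $\nu_1,\nu_2>c_1$. By the first fact, this
whole branch of the hyperbola lies in $S_j$. Along it $P_j$ is an affine
function of $\nu_1+\nu_2$. Letting $\nu_1\to\infty$, we see that the slope is
$P_{j+1}(c_1,\nu_3,\dots)$, and that $(c_1,\nu_3,\dots)\in S_{j+1}$. The slope
is therefore nonnegative by induction.

So moving to the point of the branch where $\nu_1=\nu_2$ does not increase
$P_j$. If $\nu_1\ne\nu_2$, it strictly decreases the sum of the entries, and
the new entries lie between the old ones. Now minimize the sum of the entries
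over the compact set of points of $S_j$ with entries in $[\min\nu,\max\nu]$
and with $P_j\le P_j(\nu)$. The minimizer has equal entries, as asserted.

For $j=0$ this point is $(1,\dots,1)$, where $P_0=0$. It remains to treat
$S_{l+1}$ and the points with equal entries for $1\le j\le l$.

\medskip
\noindent\emph{Step 3: the set $S_{l+1}$.}
Here $K=d-1$, $\sigma_K'=-t\sigma_{K-1}'$ and $\sigma_{K-1}'\ge0$. Newton's
inequality for $\nu$ gives
\[
 -\sigma_{K+1}\ge\frac{n-k+K}{(K+1)(n-k)}\,t^2\sigma_{K-1}' .
\]
(If $\sigma_{K-1}'=0$, then $\sigma_K'=0$, and hence $\sigma_{K+1}'=0$.) Thus
$P_{l+1}\ge(\omega-|t|+c\,t^2)\sigma_{K-1}'$, where
\[
 c=\frac{l+1}d+\frac{(k+1)(d-1)}{d(n-k)}\ge\max\Bigl\{\frac{l+1}d,\frac1\mu\Bigr\}.
\]
If $c|t|\ge1$ we are done. Otherwise $nz=1+|t|<\frac{k+1}{l+1}$, so
$lz\le k/n<\frac12$. By \eqref{eq:Ebounds}, every $\omega\ge\omega_*$ then
satisfies
\[
 \omega\ge2(1+|t|)A_0B_0\ge(1+|t|)\frac{\mu-|t|}{1+\mu}
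 \ge|t|\Bigl(1-\frac{|t|}\mu\Bigr).
\]
Hence $P_{l+1}\ge0$.

\medskip
\noindent\emph{Step 4: points with equal entries.}
Let $1\le j\le l$ and $\nu=(x,\dots,x)\in S_j$, so that $x>0$. Put
$N=n-j\ge2K+2$ and
\begin{gather*}
 w=\frac{x-t}{Nx}\in\Bigl(\frac1N,\frac1K\Bigr),\qquad a=Kw,\qquad
 A=1-a,\qquad B=1-Lw,\\
 G=\frac{w-1/N}{AB},\qquad h=\frac{1-x}{jx},\qquad
 \varpi=\frac{nA_0B_0}{NxAB}.
\end{gather*}
Then $\sigma_i=\binom Nix^i(1-iw)$, and therefore
\[
 \frac{\sigma_{i+1}}{x\sigma_i}=-1+\frac{N+1}{(1+w)(i+1)}
 -\frac{w(Nw-1)}{(1+w)(1-iw)},\qquad
 \frac{\sigma_{K-1}'}{\sigma_K}-\frac{\sigma_{L-1}'}{\sigma_L}=\frac d{NxAB}.
\]
Substituting, we find that $T:=P_j/(d\sigma_K)$ is given by
\begin{equation}\label{eq:T}
 T=jx\Bigl[\frac{N+1}{(1+w)(K+1)(L+1)}-h
 +G\Bigl(\frac{Nw^2}{1+w}-h\Bigr)\Bigr]+E(\varpi-1).
\end{equation}
The condition $R_j=0$ reads $x^d\gamma_k=c_0\gamma_l$, where
$c_0=\prod_{i=1}^d\frac{L+i}{l+i}$ and
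\[
 \gamma_k=\frac{NA}{nA_0}=1+\frac{|t|(kx-K)}{nxA_0},\qquad
 \gamma_l=\frac{NB}{nB_0}=1+\frac{|t|(lx-L)}{nxB_0}.
\]
The inequality $\gamma_k\le\gamma_l$ is equivalent to $x\le1-jz$, and also to
$x^d\ge c_0$. Since $c_0^{1/d}\le K/k<1-jz$, it must hold. Consequently
\[
 \frac{L+1}{l+1}\le c_0^{1/d}\le x\le1-jz,\qquad h\le\frac1{L+1},\qquad
 xw\le z\le(1-jz)w .
\]
These bounds give $B\le(1+jw)B_0$ and $x(1+jw)\le1$. Hence
\begin{equation}\label{eq:varpi}
 \frac1\varpi=\frac{xB}{B_0}\gamma_k\le\gamma_k\le\gamma_l\le\frac{N(1+jw)}n .
\end{equation}
We also record the identity
\begin{equation}\label{eq:Q}
 Q:=\frac1{\gamma_k}-1=jxKBG\Bigl(h-\frac1K\Bigr).
\end{equation}

\smallskip
\noindent\emph{Case 1: $h\le1/K$, that is, $x\ge K/k$.}
Suppose first that $E\le2z/B_0$. Since $z(1+jw)\le1/K$, we have
$E-\frac1{KB}\le z(1+jw)/B$. By \eqref{eq:varpi},
$0\le-Q\le j(w-1/N)/(1+jw)$. Using also $z\le x/K$, we obtain
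\[
 E(\varpi-1)-jxG\Bigl(h-\frac1K\Bigr)\ge Q\Bigl(E-\frac1{KB}\Bigr)
 \ge-\frac{jx}KAG .
\]
Insert this in \eqref{eq:T} and use $L+1\le K$. This gives
$\frac K{jx}T\ge\Lambda_1-G\Lambda_2$, where
\[
 \Lambda_1=\frac{(N+1)K}{(K+a)(K+1)}-1>0,\qquad
 \Lambda_2=2-a-\frac{Na^2}{K+a}.
\]
Since $KB\ge1$, we have $G\le(a-K/N)/(1-a)$. We claim that
\begin{equation}\label{eq:elem}
 \Lambda_1>\frac{(a-K/N)_+(\Lambda_2)_+}{1-a}\qquad(0\le a<1).
\end{equation}
Indeed $\Lambda_2\le(1-a)(2+a)$. So the derivative of the right side in $N$
is at most $3K/N^2$, while that of the left side is at least $K/(K+1)^2$. We
may therefore take $N=2K+2$. For $K=1$,
\[
 \Lambda_1-\frac{(a-\frac14)\Lambda_2}{1-a}=\frac{20a^2-25a+8}{4(1-a)}>0 .
\]
For $K\ge2$ we have $\Lambda_1\ge\frac59$, $K/N\ge\frac13$ and
$\Lambda_2\le2-a-2a^2$, and for $a\ge\frac13$,
\[
 \frac59-\frac{(a-\frac13)(2-a-2a^2)}{1-a}
 =\frac{(3a-2)^2(2a+3)+2a-1}{9(1-a)}>0 .
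\]
This proves \eqref{eq:elem}. Moreover $\Lambda_2\le-\frac12$ for $a$ near $1$.
By compactness, $T\ge c_3(1+G)$ with $c_3=c_3(n,k,l)>0$.

By \eqref{eq:Ebounds} this covers $\omega=\omega_*$. By \eqref{eq:varpi},
increasing $\omega$ by $\delta$ lowers $T$ by at most $\delta jG/(nx)$. So
$T\ge0$ for $\omega_*\le\omega\le\omega_*+\delta$, with $\delta=\delta(n,k,l)$.

\smallskip
\noindent\emph{Case 2: $h>1/K$.}
Since $h\le1/(L+1)$, we have $L\le K-2$. Let $\omega\ge\omega_*$, so that
$E\ge2z\ge2xw$. Put $\beta=\min\{1,2B_0\}$. By \eqref{eq:varpi} and
\eqref{eq:Q},
\[
 E(\varpi-1)\ge E\varpi(1-\gamma_k)=\frac{EB_0}{xB}Q
 \ge jxG\,a\beta\Bigl(h-\frac1K\Bigr).
\]
We claim that
\begin{equation}\label{eq:beta}
 (1-\beta)(Kh-1)\le\frac k{K+1}\le\frac N{K+1}-1 .
\end{equation}
The second inequality is $n>2k$. For the first we may assume
$1-\beta=2lz-1>0$, so that $2d<k$ and $A_0<\frac12$. If $j\le K+1$, then
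\[
 1-\beta\le\frac{l-d}k\le\frac{2L+1}k,\qquad Kh-1\le\frac{d-1}{L+1},
\]
and the product is less than $1$. If $j>K+1$, we use $\gamma_k>0$, which says
that $j(Kh-1)<nA_0/|t|$. Since $|t|=nz-1>\frac n{2k}(1-\beta)$, the product is
less than $2kA_0/j<k/(K+1)$. This proves \eqref{eq:beta}.

Now put
\[
 \Xi=1-\frac{K(K+1)w^2}{1+w}=\frac{A(1+(K+1)w)}{1+w}.
\]
Then $a\ge1-\Xi$, and \eqref{eq:beta} gives
\[
 \frac{Nw^2}{1+w}+a\beta\Bigl(h-\frac1K\Bigr)-h\ge(1-\Xi)h-h=-\Xi h .
\]
Using $h\le1/(L+1)$ in \eqref{eq:T}, we obtain
\[
 \frac{(1+w)T}{jxh}\ge\frac{N-K}{K+1}-w-\frac{(w-1/N)(1+(K+1)w)}{1-(K-2)w}.
\]
The right side decreases in $w$. At $w=1/K$ it equals
\[
 (N-K)\Bigl(\frac1{K+1}-\frac{2K+1}{2KN}\Bigr)-\frac1K
 \ge\frac{(K+2)(2K-1)}{4K(K+1)}-\frac1K\ge0,
\]
because $K\ge2$. Thus $T\ge0$, and the proof is complete.
\end{proof}

\subsection{The $m$-Monge--Amp\`ere operators}

\begin{proposition}\label{prop:MA}
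For $3\le m\le n$, the operator $\mathcal M_m$ satisfies {\rm(R)} and
{\rm(D)}, with $p_*$ and $U$ as in Theorem \ref{thm:MA}.
\end{proposition}

\begin{proof}
Here $\mu=m-1$. With $\tau=t+\mu$ we have $\phi=(\tau/m)^{m/n}$ and
$\psi=n\tau/m$. Substitution shows that $U$ solves the equation, with
$Y_*=(1+\frac2n)(1-t)$ and $\omega_*=2(1-t)\tau/m$. This is (R).

Let $\lambda\in\Sigma(t)$, and let $\bar y$ be the mean of
$y_\alpha=\lambda_\alpha-1$ over $\alpha\ge2$. By concavity $\bar y\ge0$.
Write $\sum_{i\in I}\lambda_i$ as $\tau(1+\xi_I)$ if $1\in I$, and as
$m(1+\xi_I)$ otherwise. Let $\E_1$ and $\E_0$ be the averages over these two
classes of sets $I$. The classes have weights $\frac mn$ and $1-\frac mn$, and
$\E_1\xi=\mu\bar y/\tau$, $\E_0\xi=\bar y$.

By the Cauchy--Schwarz inequality,
$\sum_{\alpha\in I\setminus\{1\}}(y_\alpha+y_\alpha^2)/\sum_{i\in I}\lambda_i$
is at least $\frac\tau\mu\xi_I-\frac t\mu\frac{\xi_I}{1+\xi_I}$ if $1\in I$,
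and at least $\xi_I$ otherwise. Therefore
\[
 \D\ge\bar y-\frac mn\Bigl(\frac\omega\tau+\frac t\mu\Bigr)\E_1\frac\xi{1+\xi}.
\]
The factor in parentheses is positive for $\omega\ge\omega_*$.

If $t>0$, we use $\E_1\frac\xi{1+\xi}\le\mu\bar y/\tau$. This gives $\D\ge0$
for $\omega_*\le\omega\le\tau$, and $\tau\ge\omega_*+\frac12$.

Let $t\le0$. For $1\notin I$ we have the convex combination
\[
 1+\xi_I=\frac{|t|}\mu+\frac\tau{\mu m}\sum_{i\in I}
 \bigl(1+\xi_{(I\setminus\{i\})\cup\{1\}}\bigr).
\]
So $\E_0\log(1+\xi)\ge\frac\tau\mu\E_1\log(1+\xi)$. The weighted mean of the
two averages is zero on $\Sigma(t)$. Hence
$\E_1\frac\xi{1+\xi}\le\E_1\log(1+\xi)\le0$, and again $\D\ge0$.
\end{proof}

\section{The two-point comparison principle}\label{sec:two}

In this section $(f,\Gamma)$ is arbitrary and $p>1$.

\subsection{Limits of solutions}

The following gradient bound uses the standard Bernstein argument; compare
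\cite{CW}. The ellipticity property in its proof is a form of an observation
of Yuan \cite{Yu}.

\begin{lemma}\label{lem:grad}
If $0<u\le M$ solves the equation \eqref{eq:main} in $B_1$, then
$|\nabla u(0)|\le C(f,p,M)$.
\end{lemma}

\begin{proof}
We first show that $\lambda\in\Gamma$ and $\lambda_i\le0$ imply
$f_i\ge c\sum_jf_j$, with $c=c(\Gamma)>0$. Order
$\lambda_1\le\dots\le\lambda_n$, so that $f_1\ge\dots\ge f_n$. Let $q\ge i$ be
the number of nonpositive entries. The vector with $q$ zeros followed by
$n-q$ ones lies in $\Gamma$. It stays there if its first entry is replaced by
$-\varepsilon(\Gamma)$. Since $\nabla f(\lambda)\cdot\eta\ge f(\eta)>0$ for
$\eta\in\Gamma$, we get $\varepsilon f_1\le nf_{q+1}\le nf_i$.

Let $v=-u$, $\chi=1-|x|^2$ and $g(v)=-\frac15\log(1-v)$, so that $g''=5g'^2$.
At a maximum point of $\log\chi+\log|\nabla v|+g(v)$, diagonalize $D^2v$. The
first-order condition is
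\[
 \lambda_iv_i/|\nabla v|^2=-g'v_i-\chi_i/\chi .
\]
The second-order condition and the differentiated equation give
\begin{align*}
 0&\ge\sum_if_i\bigl[(\log\chi)_{ii}-2(g'v_i+\chi_i/\chi)^2+g''v_i^2\bigr]
 +g'u^p-pu^{p-1}\\
 &\ge g'^2\sum_if_iv_i^2-C\chi^{-2}\sum_if_i .
\end{align*}
Choose $i$ with $v_i^2\ge|\nabla v|^2/n$. If $\chi|\nabla v|$ is large, then
$\lambda_i<0$, so $f_i\ge c\sum_jf_j$. The last inequality then bounds
$\chi|\nabla v|$.
\end{proof}

Let $\mathcal S_p$ be the class of bounded, globally Lipschitz, nonnegative
superharmonic functions on $\R^n$ that solve $F(-D^2u)=u^p$ in the viscosity
sense \cite{CIL}. This class is closed under locally uniform limits with
uniform bounds. Each element is either positive or zero.

\begin{lemma}\label{lem:touch}
Let $W\in C^2$ be positive in a domain, with $\lambda(-D^2W)\in\Gamma$ and
$F(-D^2W)\le W^p$. If a viscosity solution $u\ge W$ equals $W$ at one point
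of the domain, then $u\equiv W$ there.
\end{lemma}

\begin{proof}
By concavity, $-F^{ij}(-D^2W)\,\partial_{ij}(u-W)\ge u^p-W^p\ge0$ in the
viscosity sense. The strong minimum principle \cite[Proposition 4.9]{CC}
applies.
\end{proof}

\subsection{Barriers}

A \emph{barrier} is a solution of \eqref{eq:kode} on an interval $(s_0,s_1)$,
with $-\infty\le s_0<s_1<\infty$, that has the following properties.
\begin{itemize}
\item $\omega(s)>0$ and $\D(\lambda,\omega(s))\ge0$ for all
$\lambda\in\Sigma(t(s))$.
\item $\kappa$ is bounded, and $\inf_{[s,s_1)}\kappa>1$ for every $s>s_0$.
\item $Y\to\infty$ as $s\to s_1$, and $V$ has a finite limit as $s\to s_0$.
\end{itemize}
We normalize its profile so that $r=0$ and $V=1$ at $s_0$. Since
$\frac d{ds}\log|V'|=\kappa t$ is bounded, $|V'|$ has a positive limit at
$s_1$. Since $|V'|=YV/(p\rho)$, the profile reaches zero there, at a finite
radius $r_1$.

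\begin{proposition}\label{prop:two}
Let $V$ be the profile of a barrier. If $u\in\mathcal S_p$ and
$\sup u=u(0)=1$, then $u(x)\ge V(|x|)$ for $|x|\le r_1$.
\end{proposition}

\begin{proof}
For $\theta>1$ let $\Lambda(\theta)$ be the Lipschitz constant of
$V_\theta^{-1}\circ u$. It is the essential supremum of
\[
 \theta^{-\frac{p+1}2}\,|\nabla u|\big/\bigl|V'\bigl(V^{-1}(u/\theta)\bigr)\bigr| .
\]
So $\Lambda$ is continuous and tends to zero as $\theta\to\infty$. Fix
$\theta_0>1$, and choose $\eta>0$ such that $\kappa\ge1+\eta$ wherever
$V\le1/\theta_0$. We will show that
\begin{equation}\label{eq:jump}
 \Lambda(\theta)\notin(1,1+\eta)\qquad\text{for }\theta\ge\theta_0 .
\end{equation}
By continuity it follows that $\Lambda(\theta)\le1$ for all $\theta>1$. Thus
$V_\theta^{-1}(u(x))\le V_\theta^{-1}(1)+|x|$, and the proposition follows on
letting $\theta\downarrow1$.

Suppose that \eqref{eq:jump} fails. Write $V$ for $V_\theta$ and put
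$g=V^{-1}\circ u$. The supremum of $g(y)-g(x)-|x-y|$ is positive and $g$ is
bounded. After replacing $u$ by a limit of its translates, we may assume that
this supremum is attained at points $x\ne y$. The Lipschitz constant of $g$
is still less than $1+\eta$. The new $u$ is not constant, so it is positive.

Let $\ell=|x-y|$ and $e=(y-x)/\ell$, and let $\Pi$ be the projection onto
$e^\perp$. Choose $\ell'<\ell$ so close to $\ell$ that
\[
 v:=\frac{g(y)-g(x)}{\ell'}\in(1,1+\eta).
\]
The theorem on sums \cite[Theorem 3.2]{CIL} gives
$(e,X_1)\in\overline J^{2,+}g(y)$ and $(e,X_0)\in\overline J^{2,-}g(x)$ such
that, as quadratic forms,
\[
 X_1[\xi]-X_0[\xi']\le\frac1{\ell'}|\Pi(\xi-\xi')|^2\qquad(\xi,\xi'\in\R^n).
\]
For $\xi\perp e$ put $H_1[\xi]=\sup_{c\in\R}X_1[\xi+ce]$. This is a finite
quadratic form on $e^\perp$, and $X_1\le0\oplus H_1$. Maximizing over $\xi$ in
the last display shows that $H_1<1/\ell'$ and $X_0\ge0\oplus H(0)$, where
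\[
 H(\sigma)=H_1\bigl(\mathrm{Id}-(\ell'-\sigma)H_1\bigr)^{-1},
 \qquad 0\le\sigma\le\ell' .
\]
Note that $dH/d\sigma=-H^2$.

Run along the profile from $r=g(x)$ to $r=g(y)$, and set $\sigma=(r-g(x))/v$.
Let $\lambda_2,\dots,\lambda_n$ be the eigenvalues of $\rho H(\sigma)$, and let
$\lambda_1=t$. By \eqref{eq:prof},
\[
 J:=\frac{F\bigl((-V'')\oplus|V'|H\bigr)}{V^p}=\frac{f(\lambda)}{\phi(t)} .
\]
Since $u=V(g)$ and $V'<0$, the viscosity inequalities at $x$ and $y$ give
$J\le1$ at the initial point and $J\ge1$ at the final point.

On the other hand, $\dot\rho=\rho$ and $\dot\sigma=\kappa\rho/v$. So
$\dot\lambda_\alpha=\lambda_\alpha-\frac\kappa v\lambda_\alpha^2$ for
$\alpha\ge2$. Wherever $J=1$ we have $\lambda\in\Sigma(t)$, and
\[
 \dot J=-\D(\lambda,\omega)
 -\Bigl(\frac\kappa v-1\Bigr)\sum_{\alpha\ge2}\Phi_\alpha\lambda_\alpha^2 .
\]
This is strictly negative unless all $\lambda_\alpha$ vanish. In that case
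$t>0$ and $\Phi_1=1/t$, so $\D=\omega(1/t-1/\psi)>0$ by \eqref{eq:basic}. Thus
$\dot J<0$ wherever $J=1$. Hence $J<1$ after the initial point, which is a
contradiction.
\end{proof}

\subsection{The end of a barrier}\label{ss:end}

Assume (R) and $1<p\le p_*$. Note that $Y_*\le p_*(\mu-1)$, since $\dot Y>0$
above this value. We describe how an orbit is continued from a point
$(t_2,Y_2)$ with $t_2<0$ and $\mu+1<Y_2\le p_*\mu$. Fix $\kappa_0>1$, and solve
\eqref{eq:kode} forward with
\begin{equation}\label{eq:feedback}
 \kappa=\max\Bigl\{\kappa_0,\ \frac{t+Y_*(t)}{t+Y}\Bigr\}.
\end{equation}
Then $\omega\ge\omega_*(t)$. Suppose that the values of \eqref{eq:feedback} on
$\{-\mu<t\le t_2,\ Y\ge Y_2\}$ are bounded by a number $\bar\kappa\le2$ with
\begin{equation}\label{eq:escape}
 \bar\kappa\,(\mu-Y_2/p)<1 .
\end{equation}
Then $\dot Y\ge cY$, and $\dot Y\ge Y^2/(2p)$ once $Y$ is large. So
$Y\to\infty$ at a finite time. Before that time $t>-\mu$, because
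$\frac d{ds}\log\phi=1-\kappa(t+Y)$.

The function $\phi(t)$ decreases along the orbit. By \eqref{eq:Yphi}, so does
$Y\phi(t)$ when $Y>2p/(p-1)$. Together with \eqref{eq:basic}, this gives
\[
 \omega\le2nY\phi(t)\le C(f,p)\,\phi(t_2).
\]
Hence, if (D) holds and $t_2$ is close to $-\mu$, this piece of orbit has the
properties required at the end of a barrier.

\section{Optimal Liouville rigidity}\label{sec:liou}

From now on we assume (R), and also (D) except in the proof of Theorem
\ref{thm:gap}. In the region $t+Y>1$, the orbits of \eqref{eq:ode} are graphs
that satisfy
\[
 \frac{dY}{dt}=-\mathcal G_p(t,Y),\qquad
 \mathcal G_p=\frac{Y(1+t+Y/p)}{\psi(t)(t+Y-1)} .
\]

\begin{proposition}\label{prop:sub}
If $1<p<p_*$, then $\mathcal S_p=\{0\}$.
\end{proposition}

\begin{proof}
Fix $Y_2<p_*(\mu-1)$ close to $p_*(\mu-1)$. Then take $t_2$ close to $-\mu$,
so that $Y_2<Y_*(t_2)$, and put
\[
 \kappa_0=\frac{t_2+Y_*(t_2)}{t_2+Y_2}>1 .
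\]
We may take $\bar\kappa$ close to $1$, and $Y_2/p$ is close to
$p_*(\mu-1)/p>\mu-1$. So \eqref{eq:escape} holds, and we continue forward from
$(t_2,Y_2)$ as in \S\ref{ss:end}.

Backward in $s$ we solve \eqref{eq:kode} with $\kappa=(t+Y_*)/(t+Y)$, so that
$\omega=\omega_*(t)$. This backward orbit stays in the region
$\max\{0,-t\}<Y<Y_*(t)$, for three reasons.
\begin{itemize}
\item On the graph of $Y_*$ the forward flow points upward, since $p<p_*$.
\item We have $\dot Y/Y\le1+t+Y_*$, so $Y$ does not vanish in finite time.
\item If $t<0$ and $t+Y$ is small and positive, then $\dot Y<0$, and so
$t+Y$ increases backward.
\end{itemize}
Thus $\kappa>1$. As $s\to-\infty$ we have $t\to1$, $Y\le Y_*=O(e^{2s})$ and
$\kappa\to1$. By (D) we have constructed a barrier.

By \S\ref{ss:prof}, its profile gives a $C^2$ function $V(|x|)$ with
$\lambda(-D^2V)\in\Gamma$ near the origin. Since $r>\rho$, for small $r>0$ we
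have
\begin{equation}\label{eq:strict}
 F(-D^2V)=b\,f(t,\rho/r,\dots,\rho/r)<V^p .
\end{equation}

Suppose that $\mathcal S_p$ has a nonzero element. By a dilation and a limit
of translations we obtain $u\in\mathcal S_p$ with $\sup u=u(0)=1$. Proposition
\ref{prop:two} gives $u\ge V$, with equality at the origin. By Lemma
\ref{lem:touch}, $u=V$ near the origin. This contradicts \eqref{eq:strict}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:univ} and of Theorem \ref{thm:gen}\,{\rm(i)}]
We use the doubling lemma of Pol\'a\v cik, Quittner and Souplet
\cite[Lemma 5.1]{PQS}. It says the following for a positive continuous
function $M$ on $\Omega$. If $M\operatorname{dist}(\cdot,\partial\Omega)>2i$
at some point, then there is a point $x_i$ at which the same inequality holds
and such that $M\le2M(x_i)$ on $B_{i/M(x_i)}(x_i)$.

If the corollary fails, apply this lemma with $M=u^{(p-1)/2}$ and rescale. We
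obtain solutions $u_i$ in $B_i$ with $u_i(0)=1$ and $u_i\le2^{2/(p-1)}$. By
Lemma \ref{lem:grad}, a subsequence converges to a nonzero element of
$\mathcal S_p$. This contradicts Proposition \ref{prop:sub}.

Applying the corollary on large balls proves (i) for $p>1$. For $p\le1$, a
solution satisfies $-\Delta u\ge nu^p$ by \eqref{eq:basic}. This inequality
has no positive entire solution when $p\le\frac n{n-2}$; see \cite{AS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}\,{\rm(iii)}]
Let $p>p_*$. All regular orbits are tangent at $(1,0)$ to the line
$Y=(1+\frac2n)(1-t)$. In a thin sector around this line and close to $(1,0)$,
we have $\partial_Y\mathcal G_p<0$. Also $\mathcal G_p<\mathcal G_{p_*}$. If the
regular orbit $Y_p$ satisfied $Y_p\ge Y_*$ at some $t_0$ near $1$, then
$Y_p-Y_*$ would be strictly increasing on $[t_0,1)$. This is impossible, since
the difference tends to zero.

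So the orbit starts in the region $0<Y<Y_*(t)$, $t<1$. The region is forward
invariant, because $p>p_*$. In it $\frac d{ds}\log\phi$ is bounded, so the
orbit exists for all $s$. Its profile is a positive entire radial solution.
\end{proof}

\section{Unconditional classification at the critical exponent}\label{sec:class}

In this section $p=p_*$.

\subsection{Limits that attain their supremum}

\begin{proposition}\label{prop:crit}
If $u\in\mathcal S_p$ and $\sup u=u(0)=1$, then $u=U$.
\end{proposition}

\begin{proof}
Fix $t_1<1$, and let $\delta$ be given by (D). Let
$Y_2=p(\mu-1)+\varepsilon$, and consider the orbit $Y(t)$ of \eqref{eq:ode}
through $(t_2,Y_2)$. It lies strictly above $Y_*$.

Near the point $(-\mu,p(\mu-1))$ we have $\partial_Y\mathcal G_p>0$. So
$Y-Y_*$ is decreasing in $t$ there. With continuous dependence on compact
subintervals of $(-\mu,1)$, this shows that
\[
 \max_{[t_2,t_1]}(Y-Y_*)\to0\qquad\text{as }(t_2,\varepsilon)\to(-\mu,0).
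\]
Fix $t_2$ and $\varepsilon$ close to these limits. Then choose $\kappa_0>1$
close to $1$, and solve \eqref{eq:kode} through $(t_2,Y_2)$ with
$\kappa\equiv\kappa_0$. On $[t_2,t_1]$ this orbit satisfies
$\omega_*<\omega\le\omega_*+\delta$. For $t\le t_2$ it is the orbit of
\S\ref{ss:end}, and \eqref{eq:escape} holds. Hence it is a barrier starting at
$t=t_1$.

Apply Proposition \ref{prop:two}, and let
$(t_2,\varepsilon,\kappa_0)\to(-\mu,0,1)$ subject to these choices. The
starting points of the barriers tend to $(t_1,Y_*(t_1))$. If $r_0$ is the
radius at which $rU''/U'=t_1$, continuous dependence gives
\[
 u(x)\ge\frac{U\bigl(r_0+U(r_0)^{-(p-1)/2}|x|\bigr)}{U(r_0)}\qquad(x\in\R^n).
\]
As $t_1\to1$ we have $r_0\to0$. So $u\ge U$, with equality at the origin, and
Lemma \ref{lem:touch} gives $u=U$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

We use Savin's small perturbation theorem \cite{Sa}. It concerns a degenerate
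elliptic equation that is solved by zero and is smooth and uniformly elliptic
near zero. It states that viscosity solutions of sufficiently small supremum
norm satisfy a uniform interior $C^{2,\alpha}$ bound. Applied to $u_i-U$, it
shows that $u_i\to U$ in $C^{2,\alpha'}_{\rm loc}$ for some $\alpha'>0$.

The maximum of $U$ is nondegenerate. After translations and dilations that
tend to the identity, we may therefore assume that $\varphi_i=u_i-U$ satisfies
$\varphi_i(0)=0$ and $\nabla\varphi_i(0)=0$. We will show that
$\varphi_i\equiv0$ for large $i$.

Let $\mathcal L=-F^{jk}(-D^2U)\partial_{jk}-pU^{p-1}$. Since $F$ is concave and
$u^p$ is convex,
\begin{equation}\label{eq:super}
 \mathcal L\varphi_i\ge0\qquad\text{in all of }\R^n .
\end{equation}
In polar coordinates, with $t=t(r)$ along the bubble,
\begin{equation}\label{eq:L}
 -\frac{r^2}{\phi'(t)}\mathcal L=r^2\partial_r^2
 +(\psi-t)\Bigl(r\partial_r+\frac{\Delta_{\mathbb S^{n-1}}}{n-1}\Bigr)+\psi Y_* .
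\end{equation}
As $r\to\infty$ we have $t\to-\mu$ and $\psi\to0$. So for $a=(\mu-1)/2$ there
is $R_0$ such that $\mathcal Lr^{-a}>0$ for $r\ge R_0$.

Put $\delta_i=\max_{\overline B_{R_0}}|\varphi_i|$. By \eqref{eq:decay},
$\varphi_i\ge-U=o(r^{-a})$. By \eqref{eq:super}, $r^a\varphi_i$ has no negative
interior minimum in $\{r>R_0\}$. Hence
\begin{equation}\label{eq:lower}
 \varphi_i\ge-\delta_i(r/R_0)^{-a}\qquad\text{for }r\ge R_0 .
\end{equation}
If $\delta_i=0$, then $u_i\ge U$ with equality at the origin, and $u_i=U$ by
Lemma \ref{lem:touch}.

Suppose that $\delta_i>0$ along a subsequence. The functions
$\varphi_i/\delta_i$ solve linear equations whose coefficients converge in
$C^{\alpha'}_{\rm loc}$ to those of $\mathcal L$. They are bounded below by
\eqref{eq:lower}, and they vanish at the origin. By the Harnack inequality and
the Schauder estimates, a subsequence converges in $C^2_{\rm loc}$ to a
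function $h\not\equiv0$ with
\[
 \mathcal Lh=0,\qquad h(0)=0,\qquad\nabla h(0)=0,\qquad h\ge-Cr^{-a}.
\]

Let $h_q(r)$ be a coefficient of $h$ with respect to a spherical harmonic of
degree $q$. It solves the corresponding radial equation
$\mathcal L_qh_q=0$, and it is $O(r^2)$ at the origin. The indicial roots of
$\mathcal L_q$ at the origin are $q$ and $2-n-q$. So $h_0=h_1=0$.

In particular $h$ has mean zero on every sphere. The lower bound on $h$ now
shows that the spherical means of $|h|$ are $O(r^{-a})$. Thus
$h_q=O(r^{-a})$ for every $q$.

Let $q\ge2$. By \eqref{eq:L}, $\mathcal L_qr^{-c}>0$ for large $r$ whenever
\[
 c(c+1-\mu)<\frac{\mu\,q(q+n-2)}{n-1}.
\]
This holds for $c=a/2$ and for some $c>\mu$. Comparison with
$Cr^{-c}+\varepsilon r^{-a/2}$ gives $h_q=O(r^{-c})$ with $c>\mu$. By
\eqref{eq:decay}, $h_q/|U'|\to0$ as $r\to\infty$. The same is true as $r\to0$.

Translation invariance gives $\mathcal L_1|U'|=0$, and hence
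$\mathcal L_q|U'|>0$. So $h_q/|U'|$ has neither a positive maximum nor a
negative minimum, and $h_q=0$. Therefore $h\equiv0$, which is a contradiction.
\qed

\subsection{Proof of Theorem \ref{thm:gen}\,{\rm(ii)}}

Let $u$ be a positive solution of \eqref{eq:main}. Let $\mathcal H$ be the set
of locally uniform limits of translated dilations of $u$. This set is closed,
and it is invariant under translations and dilations.

The doubling lemma, applied on large balls, and Lemma \ref{lem:grad} show that
$\mathcal H$ contains a nonzero element of $\mathcal S_p$. After a dilation and
a limit of translations, it contains an element of $\mathcal S_p$ that attains
its supremum $1$ at the origin. By Proposition \ref{prop:crit}, this element
is $U$.

So a sequence of translated dilations of $u$ converges locally uniformly to
$U$. These functions are entire solutions. By Theorem \ref{thm:gap}, one of
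them has the form \eqref{eq:bubble}, and therefore so does $u$. \qed

\medskip
Theorem \ref{thm:quot} now follows from Theorem \ref{thm:gen}, Lemma
\ref{lem:orbit} and Proposition \ref{prop:quot}. Theorem \ref{thm:MA} follows
from Theorem \ref{thm:gen} and Proposition \ref{prop:MA}.

\end{document}
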